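\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BM}{\mathbb M}\nc{\BO}{\mathbb O}
\nc{\BP}{\mathbb P}\nc{\BZ}{\mathbb Z}
\nc{\bF}{\mathbf F}\nc{\bO}{\mathbf O}\nc{\Gr}{\mathbf{Gr}}
\nc{\CA}{\mathcal A}\nc{\CB}{\mathcal B}\nc{\CC}{\mathcal C}\nc{\CF}{\mathcal F}
\nc{\CH}{\mathcal H}\nc{\CK}{\mathcal K}\nc{\CM}{\mathcal M}\nc{\CN}{\mathcal N}
\nc{\CP}{\mathcal P}\nc{\CT}{\mathcal T}\nc{\CV}{\mathcal V}\nc{\CZ}{\mathcal Z}
\nc{\bD}{\dot{\mathcal D}}\nc{\one}{\mathbf 1}\nc{\eps}{\varepsilon}
\nc{\GL}{\on{GL}}\nc{\Rep}{\on{Rep}}\nc{\IC}{\on{IC}}\nc{\Hom}{\on{Hom}}
\nc{\RHom}{\on{RHom}}\nc{\End}{\on{End}}\nc{\Ext}{\on{Ext}}\nc{\hw}{\on{hw}}

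\begin{document}

\title{Gaiotto conjecture for $\Rep_q(\GL(N-1|N))$ at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gaiotto's Satake-type equivalence for quantum $\GL(N-1|N)$ holds at every twisting $q\ne1$, including roots of unity of all orders. The quantum supergroup is taken with divided powers. The proof matches two lattices inside the generic equivalence.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gaiotto conjectures}
Put $\bF=\BC(\!(t)\!)$ and $\bO=\BC[\![t]\!]$. Let $\Gr$ be the affine Grassmannian of $\GL_N$, $N\ge2$, and let $\bD$ be the punctured determinant line bundle on it. The fundamental local equivalence of Gaitsgory and Lurie describes twisted Whittaker sheaves on $\Gr$ in terms of a quantum group; see \cite{G2} for generic twisting and \cite{CDR} for roots of unity. Gaiotto proposed an analogue for each supergroup $\GL(M|N)$, see \cite[\S2]{BFGT}.

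For $M=N-1$ no Whittaker condition is left. The conjecture then concerns the derived category $SD^b_{\GL(N-1,\bO),q}(\bD)$ of equivariant sheaves of super vector spaces with monodromy $q$ along the fibers, and its perverse heart $S\!\on{Perv}_{\GL(N-1,\bO),q}(\bD)$. The heart, equipped with the fusion product $\star$, should be the category of finite dimensional representations of quantum $\GL(N-1|N)$.

\subsection{Earlier results}
Braverman, Finkelberg and Travkin \cite{BFT} proved this for transcendental $q$, and left open the form of the quantum supergroup needed at special $q$. Travkin and Yang \cite{TY1} treated the remaining $M<N$ for $q$ not a root of unity. At $q=1$ the answer is a degenerate supergroup \cite{BFGT}.

Two recent papers deal with roots of unity. For $q$ of prime order $p$, Popkovich \cite{P} matched the irreducible sheaves with the irreducible representations of $\GL(M|N)$ in characteristic $p$. Travkin and Yang \cite{TY2} proved, under conditions on $q$, an Iwahori version of the conjecture involving the category $\mathcal O$ of a mixed quantum supergroup. They also related the spherical category to the small quantum supergroup. The spherical equivalence itself is stated there as Conjecture~1.1.3.

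\subsection{What is done in this paper?}
We prove that conjecture for $\GL(N-1|N)$, with no condition on the order of $q$. Let $\Rep_v(\GL(N-1|N))$ be the category of finite dimensional weight modules over the Lusztig form of $U_v(\mathfrak{gl}(N-1|N))$.

\begin{thm}\label{intro}
Let $v\in\BC^\times$ and $q=v^2\ne1$. There is a braided tensor equivalence
\[S\!\on{Perv}_{\GL(N-1,\bO),q}(\bD)\simeq\Rep_v(\GL(N-1|N)).\]
It takes the irreducible sheaf $\IC_\nu$ to an irreducible module whose highest weight in the mixed order is $\nu$. It extends to a $t$-exact equivalence
\[SD^b_{\GL(N-1,\bO),q}(\bD)\simeq D^b\Rep_v(\GL(N-1|N)).\]
\end{thm}

The braiding on the left is normalized in \S\S\ref{fusion},\,\ref{rigidity}. The hypothesis $q\ne1$ is necessary, since the degenerate supergroup of \cite{BFGT} has no irreducible projective modules, while $\GL(N-1|N)$ has some. Together with \cite{BFGT}, the theorem therefore describes the category for every $q\in\BC^\times$.

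\subsection{Outline of the proof of the main theorem}
As in \cite{BFT}, we study the tensor powers of the tautological sheaf $\CV$ and then produce enough projective objects. Factorizable sheaves are not used, and the generic equivalence enters only through a Pieri rule.

We deform $q$ over $R=\BC[\![h]\!]$. Over the fraction field, the endomorphisms of the $r$-th power of the tautological object form the same quotient of the Hecke algebra on both sides. This quotient thus acquires two $R$-lattices, and the first main step is that they coincide (Proposition~\ref{lattice}). To see this we let $\CV$ act on sheaves with Iwahori level structure and generic torus monodromy. That category is simple enough for the Hecke action to be computed even modulo $h$, and one recovers the tensor space.

The second main step is that sheaves on certain {\em Steinberg} orbits are clean and projective (Proposition~\ref{steinberg}). Morphisms between projectives commute with reduction modulo $h$, so the two categories have the same projective objects, and the theorem follows.

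\subsection{}
The case $M<N-1$ at roots of unity is not settled here. It would require Whittaker sheaves with coefficients in $R$, and a different proof of rigidity, since the quantum dimension $[N-M]$ can vanish.

Several ingredients have earlier sources. The use of tangles follows Etingof's argument in \cite[Lemma~4.3.2]{BFT}. Lemma~\ref{milnor} is close to Nadler's criterion for commuting nearby cycles \cite{Na}. The passage from a splitting to a duality in Lemma~\ref{dual} is in the spirit of \cite{EP}. Standard objects at Iwahori level are built by convolution as in \cite{AB,TY2}, and Lemma~\ref{parity} adapts the parity argument of \cite{BGMRR}.

\section{Quantum supergroups}

\subsection{Coefficients and weights}
A {\em coefficient ring} $\Bbbk$ is a field or a discrete valuation ring containing $\mathbb Q$, with a unit $v$ such that $q-1$ is a unit, where $q=v^2$. Let $v_0$ be the complex number in Theorem~\ref{intro}. We mostly use $\BC$ with $v=v_0$, the ring $R=\BC[\![h]\!]$ with $v=v_0e^h$, and its fraction field $Q$. A bar denotes derived reduction modulo $h$. A module or perverse sheaf over $R$ is {\em flat} if its reduction is again a module or a perverse sheaf.

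Let $X=\BZ^{N-1}\oplus\BZ^N$. For $\nu=(\lambda,\theta)=\sum\lambda_j\delta_j+\sum\theta_i\eps_i$ put
\[|\nu|=\sum\lambda_j+\sum\theta_i,\qquad(\nu,\nu)=\sum\theta_i^2-\sum\lambda_j^2.\]
We call $\nu$ {\em dominant} if $\lambda$ and $\theta$ are weakly decreasing, {\em regular} if they are strictly decreasing, and {\em positive} if all entries are positive. The {\em mixed order} on $X$ is the lexicographic order for the sequence
\begin{equation}\label{seq}
(\theta_1,\lambda_1,\theta_2,\dots,\lambda_{N-1},\theta_N).
\end{equation}
It refines the dominance order of the mixed Borel subalgebra of \cite[\S2.1]{BFT}. The largest weight of a module $E\ne0$ is denoted $\hw(E)$. It is additive under tensor products.

\subsection{The Lusztig form}
Let $U$ be the divided power form of \cite[\S3]{EK}, \cite[\S2]{DLZ}. It is built from the distinguished Borel subalgebra, for which $\eps_1>\dots>\eps_N>\delta_1>\dots>\delta_{N-1}$. It has a PBW basis made of divided powers of even root vectors and square-free monomials in odd ones.

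Let $\Rep(\Bbbk)$ be the category of $X$-graded $U$-modules, finite over $\Bbbk$, on which the Cartan part acts through the grading and the parity is $\sum\lambda_j$. The product formula for the universal $R$-matrix \cite{KT} is integral, so this category is braided. Its $\Bbbk$-free objects form a ribbon category. The category $\Rep_v(\GL(N-1|N))$ is the product of $\Rep(\BC)$ with super vector spaces. The geometric category splits in the same way, so from now on sheaves have ordinary coefficients.

\subsection{Tensor powers}\label{powers}
Let $V$ be the tautological module. Its twist is $v$, and its braiding satisfies
\begin{equation}\label{quadratic}
(\beta-v)(\beta+v^{-1})=0.
\end{equation}
So the Hecke algebra $\CH_r=\langle T_1,\dots,T_{r-1}\rangle$ acts on $V^{\otimes r}$. The weight space $V^{\otimes r}_\mu$ is a {\em signed permutation module} \cite[\S3]{DLZ}. That is, it is induced from the character of the parabolic subalgebra of type $\mu$ that equals $v$ on the $\eps$-blocks and $-v^{-1}$ on the $\delta$-blocks.

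Call a partition $\kappa$ a {\em hook} if $\kappa_{N+1}\le N-1$. Over $Q$ we have Schur--Weyl duality \cite{BR,Mi}:
\[V^{\otimes r}=\bigoplus_\kappa V_\kappa\otimes S^\kappa,\qquad V_\kappa\otimes V=\bigoplus_{\kappa^+}V_{\kappa^+}.\]
Here $\kappa$ runs over hooks of size $r$, the $V_\kappa$ and the Specht modules $S^\kappa$ are irreducible and pairwise distinct, and $\kappa^+$ runs over hooks obtained by adding a box. The weight $\nu(\kappa)=\hw(V_\kappa)$ is given by
\[\theta_i=\max(\kappa_i-i+1,0),\qquad\lambda_j=\max(\kappa'_j-j,0).\]
The twist of $V_\kappa$ is $v^{(\nu(\kappa),\nu(\kappa))}$, and the exponent is $|\kappa|$ plus twice the sum of the contents of $\kappa$.

Every regular positive $\nu$ equals some $\nu(\kappa)$. The distinguished highest weight of $V_\kappa$ is then $\nu+\eta$, where $\eta=\sum(i-1)\eps_i+\sum(j-N)\delta_j$.

\subsection{Steinberg modules}
Let $\Bbbk$ be a field, and let $\ell\in\{2,3,\dots,\infty\}$ be the order of $q$. A regular weight is {\em Steinberg} if $q^{\theta_i+\lambda_j}\ne1$ for all $i,j$ and, in case $\ell<\infty$,
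\[\theta_1\equiv\dots\equiv\theta_N,\qquad\lambda_1\equiv\dots\equiv\lambda_{N-1}\pmod\ell.\]
There are Steinberg weights with arbitrarily large entries and gaps.

For regular $\nu$, let $L$ be the Weyl module with highest weight $\nu+\eta$ over the even part $U_0$. Let $P_\nu$ be the Kac module induced from $L$ through the standard parabolic subalgebra $U_+\supset U_0$. It is defined over any coefficient ring.

\begin{lem}\label{kac}
If $\nu$ is Steinberg, then $P_\nu$ is irreducible, projective and injective.
\end{lem}

\begin{proof}
The $U_0$-module $L$ is irreducible and projective. This is clear for $\ell=\infty$. For $\ell<\infty$, $L$ is the product of the Steinberg module and a Frobenius pullback, up to determinants; see \cite[Ch.~3]{Do} and \cite{Ne}.

Let $\Gamma^\pm$ be the ordered products of all positive, resp.\ negative, odd root vectors. The module $P_\nu$ is free over the quantum exterior algebra generated by the latter, whose socle is spanned by $\Gamma^-$. Hence any nonzero submodule meets the bottom layer $L'=\Gamma^-L$. This layer is an irreducible $U_0$-module, because it has the character of $L$ times determinants. On a highest vector $w$ one has \cite{Z1,Z2}
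\[\Gamma^+\Gamma^-w=\pm v^c\prod_{i,j}[\theta_i+\lambda_j]\,w\ne0,\]
where $[n]$ is the quantum integer and $c\in\BZ$. So $P_\nu$ is irreducible.

Comparing dimensions, $P_\nu$ is also induced from $L'$ through the opposite parabolic subalgebra. Its restriction to $U_+$ is therefore induced from the $U_0$-module $L'$. By the tensor identity, $P_\nu\otimes P_\nu$ is induced from the projective $U_0$-module $L\otimes L'$, so it is projective. Finally, $P_\nu$ is a summand of $P_\nu\otimes P_\nu^*\otimes P_\nu$, and projectives are injective in a rigid tensor category.
\end{proof}

\section{Orbits and fusion}

\subsection{Orbits}\label{orbits}
Let $G=\GL_N\supset G'=\GL_{N-1}$, and put $K=G(\bO)$, $K'=G'(\bO)$. Let $B\subset G$ be the upper and $B'\subset G'$ the lower triangular subgroup. Denote by $I\subset K$ and $I'\subset K'$ the corresponding Iwahori subgroups.

Define $g_0\in G$ by $e_i\mapsto e_i+e_N$ for $i<N$, and $e_N\mapsto e_N$. Its stabilizer in $B'\times B$ is trivial, so $G^\circ=B'g_0B\cong B'\times B$ is open in $G$. Put $\tau=t^{-1}$ and $g_\nu=\tau^\lambda g_0\tau^\theta$. The $K'$-orbits in $\Gr$ are
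\[\BO_\nu=K'g_\nu K/K,\qquad\nu\ \text{dominant},\]
see \cite[\S\S3.3, 4.1]{BFT}. The stabilizer in $K'$ or $I'$ of a lattice, or of a chain of lattices, is connected, since it is open in an affine space of matrices.

The $k$-th partial sum of \eqref{seq} is the largest order of pole among certain minors of any $g\in K'g_\nu K$. These are the minors of size $\lceil k/2\rceil$ that involve the last row ($k$ odd) or avoid it ($k$ even). In particular the boundary of $\BO_\nu$ consists of orbits with smaller index.

\begin{lem}\label{cells}
Let $\nu$ be dominant.

\textup{(a)} Multiplication maps $I'\tau^\lambda I'\times^{I'}G^\circ(\bO)\times^II\tau^\theta I$ isomorphically onto an $I'\times I$-orbit $\BO^I_\nu$, which is dense in $K'g_\nu K$ and has pro-unipotent stabilizers. Consequently
\[\dim\BO_\nu=\sum_{i<j}(\theta_i-\theta_j)+\sum_{i<j}(\lambda_i-\lambda_j).\]

\textup{(b)} If $\nu$ is regular, then
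\[K'\tau^\lambda I'\times^{I'}G^\circ(\bO)\times^II\tau^\theta K/K\longrightarrow\BO_\nu\]
is an isomorphism. If $\theta$ is strictly decreasing, then $G^\circ(\bO)\times^II\tau^\theta K/K$ maps isomorphically onto a dense $I'$-orbit $\BO'_\theta\subset\BO_{(0,\theta)}$. In both cases the stabilizers are pro-unipotent.
\end{lem}

\begin{proof}
(a) Dominance gives $I\tau^\theta I=I\tau^\theta B(\bO)$ and $B(\bO)\tau^\theta\subset\tau^\theta B(\bO)$, with mirror statements for $\lambda$. So every point of the source has the form $(b'\tau^\lambda,g_0,\tau^\theta b)$ with $b'\in B'(\bO)$, $b\in B(\bO)$. Its image $b'g_\nu b$ determines $(b',b)$, because $B'(\bF)\times B(\bF)$ acts freely on $G^\circ(\bF)$. The stabilizers embed into the stabilizer of $g_0$ in $I'\times I$, which is pro-unipotent.

General elements of $K'$ and $K$ factor as $b'u'$ and $ub$, with $u'$ upper and $u$ lower unipotent. The element $(\tau^{-\lambda}u'\tau^\lambda)g_0(\tau^\theta u\tau^{-\theta})$ lies in $K$, and it lies in $G^\circ(\bO)$ for general $u',u$. This proves density. The dimension is now read off from the source.

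(b) As in (a), the sources are homogeneous with pro-unipotent stabilizers. Modulo their right Iwahori or maximal compact subgroups, the three factors have dimensions $\sum_{i<j}(\lambda_i-\lambda_j)$, $\binom N2$ and $\sum_{i<j}(\theta_i-\theta_j-1)$. So the maps are coverings of their images, and they are bijective because stabilizers are connected.
\end{proof}

By (a), the stabilizer of $g_\nu$ in $K'\times K$ has an open orbit on the flag variety of $G'\times G$. By the theorem of Brion and Vinberg \cite{Bri} it has finitely many orbits there. So $K'g_\nu K$ is a finite union of $I'\times I$-orbits.

\subsection{Twisted sheaves}\label{sheaves}
Let $D(\Bbbk)$ be the bounded constructible $K'$-equivariant derived category of $q$-monodromic sheaves on $\bD$ with finite dimensional support. Here monodromic means equivariant against the rank one local system on $\mathbb G_m$ with monodromy $q$. Let $\CC(\Bbbk)$ be its perverse heart.

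Let $\Bbbk$ be a field. Each orbit carries at most one irreducible local system of this kind, and its rank is one. If there is one, $\nu$ is called {\em relevant}, and we write $\Delta_\nu,\nabla_\nu,\IC_\nu$ for the $!$, $*$ and intermediate extensions in perverse normalization. Regular weights are relevant, and for them $\Delta_\nu$ is defined over any coefficient ring.

We denote by $\chi(\CM)$ the function given by the Euler characteristics of the stalks. The functions of irreducible perverse sheaves are linearly independent. For $\CM$ over $R$ we have $\chi(\bar\CM)=\chi(\CM_Q)$.

The bundle $\bD$ defines a central extension of $G(\bF)$, split over $K$, and hence one of $G'(\bF)$. We also use $q$-monodromic sheaves on these extensions that are equivariant under Iwahori subgroups, on the left and on the right, against rank one local systems on the maximal tori. The monodromy vectors of these local systems are the left and right {\em types}. Sheaves with matching types can be convolved.

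We recall some standard facts \cite{Lu,LY}. For $w$ in the extended affine Weyl group and any right type, the cell $IwI$ has a standard sheaf $J^!_w$ and a costandard sheaf $J^*_w$. Their left type is a permutation of the right type if $w$ lies in the finite Weyl group $W$. It is $q^\theta$ times the right type if $w=\tau^\theta$; this fixes our sign convention for types. One has $J^!_w*J^!_{w'}=J^!_{ww'}$ when the lengths add, and likewise for $J^*$. The sheaf $J^*_{w^{-1}}$ is inverse to $J^!_w$. A simple reflection $s$ is {\em integral} for a type if the monodromy along its affine coroot is trivial. Otherwise $J^!_s=J^*_s$.

\subsection{Fusion}\label{fusion}
For $\mathbf x\in\BA^n$ consider the $\BC[t]$-lattices in $\BC(t)^N$ that agree with the standard one away from the points $x_a$. Bounding the poles and taking the punctured determinant bundle, we get a family $Y\to\BA^n$. It is closed in $\BA^n\times Z$ for a smooth variety $Z$. A smooth group scheme with fibers $G'\big(\BC[t]/\prod(t-x_a)^m\big)\times\mathbb G_m$ acts on $Y$, with finitely many orbits in each fiber. Over the space $\on{Conf}$ of distinct points everything factorizes, and objects $\CM_1,\dots,\CM_n\in D(\Bbbk)$ define a complex $\CK=\boxtimes\CM_a$.

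\begin{lem}\label{milnor}
Let $y\in Y_0$. For every sufficiently small closed ball $\mathsf B\subset Z$ around $y$ there is a ball $\mathsf U\subset\BA^n$ around $0$ such that the direct image of $\CK|_{Y\cap(\mathsf U\times\mathsf B)}$ is locally constant on $\mathsf U\cap\on{Conf}$.
\end{lem}

\begin{proof}
The squared distance $\varrho$ from $y$ has finitely many critical values on each orbit in $Y_0$. So a small sphere is transversal to all these orbits. Transversality at a point means that $d\varrho$ does not vanish on the image of the Lie algebra, and this is an open condition on $Y$. By compactness the sphere is transversal to all orbits in the fibers over some $\mathsf U$. Over $\on{Conf}$, the products of orbits form a locally trivial Whitney stratification adapted to $\CK$. The claim follows from Thom's first isotopy lemma.
\end{proof}

For a convex cone $\Omega\subset\on{Conf}$, let $j\colon Y|_\Omega\to Y$ be the inclusion and put $\Psi_\Omega=(j_*\CK)|_{Y_0}$. By the lemma, the direct image of $j_*\CK|_{Y\cap(\mathsf U\times\mathsf B)}$ is constant on $\mathsf U\cap\overline\Omega$. Computing on stalks, we get two consequences. The restriction map $\Psi_\Omega\to\Psi_{\Omega'}$ is an isomorphism for $\Omega'\subset\Omega$. So is the map from $\Psi_\Omega$ to the iterated nearby cycles obtained by first restricting $j_*\CK$ to a face of $\Omega$.

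Define $\CM_1\star\dots\star\CM_n$ as $\Psi_\Omega$ for the real chamber $x_1<\dots<x_n$. For $n=2$ this is the fusion product of \cite{BFT}. It is $t$-exact over a field, commutes with extension of coefficients, and has unit $\one=\IC_0$. The faces of the chamber give associativity isomorphisms, which satisfy the pentagon axiom because restriction maps are transitive.

Moving $\Omega$ along paths in $\on{Conf}$ gives a braiding $\beta$; the hexagon axioms come from homotopies of paths for $n=3$. One sign needs care. Exchanging two points multiplies the factorization of the determinant by $(-1)^{d_1d_2}$, where $d_a$ is the value of $|\nu|$ on the support of $\CM_a$. We absorb this sign using the $\{\pm1\}$-equivariant structure that the square root $v$ defines on $q$-monodromic sheaves. Then $\beta^2$ is the monodromy of nearby cycles.

Let $\vartheta$ be $v^{-|\nu|}$ times the monodromy automorphism for loop rotation. Rotation acts on $Y$ compatibly with factorization, so
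\[\vartheta_{\CM\star\CN}=\beta^2\circ(\vartheta_\CM\star\vartheta_\CN).\]
Rotation $t\mapsto st$ followed by $s^\lambda\in K'$ fixes the point $g_\nu K$. Comparing this lattice with the standard one through $\tau^\lambda\bO^N$, we find that it acts on the determinant line with weight
\[\sum\frac{\theta_i(\theta_i+1)}2-\sum\frac{\lambda_j(\lambda_j-1)}2=\frac{(\nu,\nu)+|\nu|}2.\]
We orient the circle, for both $\beta$ and $\vartheta$, so that this gives
\begin{equation}\label{twist}
\vartheta|_{\IC_\nu}=v^{(\nu,\nu)}.
\end{equation}

The same construction applies when an extra point $x_0=0$ carries Iwahori level structures, since the orbits are still finite in number. So the $I'\times I$-equivariant sheaves of fixed types form a right module category over $D(\Bbbk)$. The action is $t$-exact over a field, and it comes with a twist $\vartheta$ and with actions of the braid groups of $\BC^\times$.

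\subsection{Highest weights}
For a nonzero perverse sheaf $\CM$ over a field, let $\hw(\CM)$ be the largest $\nu$ such that $\BO_\nu$ lies in its support. Then $\IC_{\hw(\CM)}$ is a composition factor of $\CM$, and $\hw(\CM)$ is determined by $\chi(\CM)$.

\begin{lem}\label{top}
$\hw(\CM\star\CN)=\hw(\CM)+\hw(\CN)$.
\end{lem}

\begin{proof}
By exactness we may take $\CM=\IC_\nu$ and $\CN=\IC_{\nu'}$. Bounds on the poles of minors are closed conditions in the family, so $\hw(\CM\star\CN)\le\nu+\nu'$. The section
\[t^{-\lambda}(t-x)^{-\lambda'}g_0\,t^{-\theta}(t-x)^{-\theta'}\]
shows that $\BO_{\nu+\nu'}$ lies in the special fiber of the closure of the family $\BO_\nu\times\BO_{\nu'}$. By Lemma~\ref{cells} it is dense in a component of that fiber, so it misses the closure of the boundary family. At a general point of a component, the Milnor fiber is a nonempty disjoint union of balls, as one sees on the normalization. Our sheaf is a shifted rank one local system on it, so the stalk of the nearby cycles is nonzero.
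\end{proof}

\section{The Gaiotto category}

\subsection{Generic $q$}
The lattices $L\supset\bO^N$ of colength one form a projective space $\BP^{N-1}$. Over its chart $u_N\ne0$, the bundle $\bD$ has a $K'$-invariant section, and hence carries a rank one $q$-monodromic local system. Let $\CV$ be its extension by zero, in perverse normalization. It is clean because $q-1$ is a unit, and over a field it is $\IC_{\eps_1}$. Sublattices of colength one give in the same way a clean sheaf $\CV^\vee$, equal to $\IC_{-\eps_N}$ over a field. Both have twist $v$. A {\em word} is a fusion product of copies of $\CV$ and $\CV^\vee$, or a tensor product of copies of $V$ and $V^*$. Words are flat over $R$.

We use the following result \cite[Theorems 2.5.1, 4.5.2, Corollary 4.2.3]{BFT}. For transcendental $q\in\BC$, there is a tensor equivalence between the Gaiotto category and the representations of the generic quantum supergroup, taking $\IC_\nu$ to the irreducible module of mixed highest weight $\nu$.

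The algebraic closure of $Q$ is abstractly isomorphic to $\BC$, and $q\in Q$ is transcendental over $\mathbb Q$. So in $\CC(Q)$ we have the Pieri rule
\begin{equation}\label{pieri}
\IC_{\nu(\kappa)}\star\CV\cong\bigoplus_{\kappa^+}\IC_{\nu(\kappa^+)}.
\end{equation}
This is the only consequence of that theorem that we need.

\begin{lem}\label{lift}
Let $A,A'$ be flat objects of $\CC(R)$ or of $\Rep(R)$. Then $\Hom(A,A')$ is a lattice in $\Hom(A_Q,A'_Q)$, and $\Hom(A,A')/h\to\Hom(\bar A,\bar A')$ is injective. It is bijective if $\Ext^1(\bar A,\bar A')=0$.
\end{lem}

\begin{proof}
The first two claims follow from the exact sequence $0\to A'\xrightarrow{h}A'\to\bar A'\to0$. For sheaves, $\Hom(A,A'[1])$ is a finite $R$-module whose reduction embeds into $\Ext^1(\bar A,\bar A')$. If the latter vanishes, so does the former. For modules, the obstruction to lifting a morphism from $A'/h^n$ to $A'/h^{n+1}$ lies in $\Ext^1(\bar A,\bar A')$, and $R$ is complete.
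\end{proof}

\subsection{Rigidity}\label{rigidity}
Over $Q$ we have $\CV\star\CV=\IC_{2\eps_1}\oplus\IC_{\eps_1+\delta_1}$. By \eqref{twist}, $\beta^2$ acts on the summands by $v^2$ and $v^{-2}$. Multiplying the braiding by $(-1)^{d_1d_2}$ if necessary, we arrange that $\beta$ acts by $v$ on the first summand. This completes its normalization.

\begin{lem}\label{hecke}
The braiding of $\CV\star\CV$ satisfies \eqref{quadratic} over $R$.
\end{lem}

\begin{proof}
By Lemma~\ref{lift} we may work over $Q$. Let $b=\pm v^{-1}$ be the second eigenvalue. By \eqref{pieri}, the multiplicity space of $\IC_{2\eps_1+\delta_1}$ in $\CV^{\star3}$ has dimension two, and $\beta_1$ has eigenvalues $v,b$ on it. By \eqref{twist}, $\gamma=\beta_1\beta_2\beta_1$ satisfies $\gamma^2=1$ there. If $\gamma$ were a scalar, we would get $\beta_1=\beta_2$ and $v^6=1$. Hence $-1=\det\gamma=(vb)^3$, and $b=-v^{-1}$.
\end{proof}

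\begin{lem}\label{dual}
The object $\CV^\vee$ is dual to $\CV$ in $D(R)$.
\end{lem}

\begin{proof}
Place $\CV$ at $x$ and $\CV^\vee$ at $0$. Near the standard lattice, the support of the family consists of the lattices $\big(1+A/(t-x)\big)\BC[t]^N$, where $A$ has rank at most one and trace $x$. This chart is a cone. So the map from the costalk to the stalk of $\CV\star\CV^\vee$ at $A=0$ is the map $H^\bullet_c\to H^\bullet$ for the fiber $x=1$.

That fiber is the complement of the divisor $\langle u,w\rangle=0$ in the product of $\BP^{N-1}$ and its dual. Our sheaf is the clean extension of the Kummer local system of the function $\langle u,w\rangle/u_Nw_N$, shifted by $2N-2$. The three divisors $\langle u,w\rangle=0$, $u_N=0$, $w_N=0$ have normal crossings and monodromies $q^{\pm1}$. Hence $H^\bullet_c\to H^\bullet$ is an isomorphism. Their complement is $\BA^{2N-2}$ minus the quadric $\sum_{i<N}u_iw_i=-1$, so it is affine with Euler characteristic $1$. Thus the stalk and the costalk are both $R$, in degree zero. We obtain morphisms
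\[\one\xrightarrow{\ i\ }\CV\star\CV^\vee\xrightarrow{\ p\ }\one,\qquad pi=1.\]

Consider the two elements $(1\star p)(\beta^{\pm1}\star1)(1\star i)$ of $\End(\CV)=R$. By Lemma~\ref{hecke} their difference is the unit $v-v^{-1}$, so one of them is a unit. Reversing the braiding for the rest of this proof if necessary, assume it is the first. By naturality of $\beta$ it equals $(1\star e)(i\star1)$, where
\[e=p\circ\beta_{\CV,\CV^\vee}^{-1}\colon\CV^\vee\star\CV\to\one.\]
After rescaling $e$, one duality axiom holds. The other composite $c\in\End(\CV^\vee)=R$ then satisfies $(1\star c)\,i=i$, so $c=1$.
\end{proof}

\subsection{Two lattices}
By these lemmas and \eqref{twist}, the words in $\CC(R)$ form a ribbon category, in which $\CV$ satisfies \eqref{quadratic} and has twist $v$. Let $\mathcal{OS}$ be the oriented skein category over $R$, that is, framed oriented tangles modulo these two relations. By the universal property of tangles we get ribbon functors
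\[\Phi^g\colon\mathcal{OS}\to\CC(R),\qquad\Phi^a\colon\mathcal{OS}\to\Rep(R),\]
sending the strand $\uparrow$ to $\CV$ and $V$. Moreover $\End(\uparrow^r)=\CH_r$. See \cite[Ch.~I]{Tu} and \cite{Bru}. The next proposition is proved in \S\ref{proof lattice}.

\begin{prop}\label{lattice}
Let $f\in\CH_r$ and $n\ge0$. Then $\Phi^g(f)\in h^n\End(\CV^{\star r})$ if and only if $\Phi^a(f)\in h^n\End(V^{\otimes r})$.
\end{prop}

\begin{cor}\label{words}
The full subcategories of $\CC(R)$ and $\Rep(R)$ formed by direct summands of sums of words are equivalent as $R$-linear ribbon categories, with $\CV$ corresponding to $V$.
\end{cor}

\begin{proof}
By the proposition, $\Phi^g$ and $\Phi^a$ have the same kernel on $\CH_r$. Over $Q$, the map $\Phi^a$ is onto $\End(V^{\otimes r})$. By \eqref{pieri}, $\End(\CV^{\star r})$ has the same dimension, so $\Phi^g$ is onto as well. The resulting isomorphism of endomorphism algebras over $Q$ matches the two lattices, again by the proposition.

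There are no morphisms between words of different degrees. For words of equal degree, duality and braiding identify the Hom space with some $\End(\uparrow^r)$, compatibly with both functors. So the two categories of words are the same $R$-linear subcategory of the same quotient of $\mathcal{OS}\otimes Q$. Now add sums and summands.
\end{proof}

We denote this common category by $\CT$. An object of $\CT$ has two reductions, one in $\CC(\BC)$ and one in $\Rep(\BC)$.

\subsection{Projective sheaves}
The proof of the following proposition occupies \S\S\ref{cleanness},\,\ref{proof steinberg}.

\begin{prop}\label{steinberg}
Let $\Bbbk=\BC$, and let $\sigma$ be a Steinberg weight. Then $\Delta_\sigma=\IC_\sigma=\nabla_\sigma$. For every perverse $\CM$ and every $i\ne0$,
\[\Hom(\Delta_\sigma,\CM[i])=0=\Hom(\CM,\Delta_\sigma[i]).\]
\end{prop}

In the next lemma, $S_\sigma$ stands for $\Delta_\sigma\in\CC(R)$ or for $P_\sigma\in\Rep(R)$, and we use tensor notation in both categories. For $\sigma$ Steinberg over $\BC$, the reduction $\bar S_\sigma$ is irreducible, projective and injective.

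\begin{lem}\label{enough}
In either category, $S_\sigma$ lies in $\CT$ for every positive Steinberg $\sigma$. Every irreducible object over $\BC$ is a quotient of some $\bar S_\sigma\otimes(V^*)^{\otimes r}$ with $\sigma$ of this kind.
\end{lem}

\begin{proof}
We start with sheaves. Let $\nu'$ be regular and positive. By \eqref{pieri}, $\IC_{\nu'}$ is a summand of some $\CV^{\star r}$ over $Q$. Let $A$ be the corresponding saturated subobject over $R$. Then $\bar A$ is a subobject of $\bar\CV^{\star r}$ with $\hw(\bar A)=\nu'$. So $\IC_{\nu'}$ is a composition factor of $\CV^{\star r}$ over $\BC$.

For $\nu'=\sigma$ this factor is projective and injective, hence a summand. The inclusion and the projection lift to $R$ by Lemma~\ref{lift}, and their composite is an automorphism of $S_\sigma$. Thus $S_\sigma\in\CT$.

Given $\IC_\nu$, choose a positive Steinberg $\sigma$ such that $\nu'=\sigma-\nu$ is regular and positive. By Lemma~\ref{top}, $\bar S_\sigma$ is a composition factor, and hence a summand, of $\IC_\nu\star\CV^{\star r}$. Duality gives a nonzero morphism $\bar S_\sigma\star(\CV^\vee)^{\star r}\to\IC_\nu$.

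For modules the argument is the same, using distinguished highest weights. By \S\ref{powers}, $V^{\otimes r}$ over $\BC$ has a composition factor of highest weight $\nu'+\eta$. Its product with an irreducible module of highest weight $\nu$ has a factor of highest weight $\sigma+\eta$, which is $\bar P_\sigma$.
\end{proof}

\subsection{Equivalences}

\begin{thm}\label{main}
There is a braided tensor equivalence $\Theta\colon\CC(\BC)\to\Rep(\BC)$ matching the two reductions of every object of $\CT$. It satisfies $\hw(\Theta(\IC_\nu))=\nu$.
\end{thm}

\begin{proof}
Let $\CP^g$ and $\CP^a$ consist of the objects of $\CT$ whose geometric, resp.\ algebraic, reduction is projective. They are tensor ideals, and they are nonzero by Lemma~\ref{enough}. Take $A\in\CP^g$ and $0\ne A'\in\CP^a$. The geometric reduction of the evaluation $A'\otimes A'^*\to\one$ is nonzero, hence surjective. So the geometric reduction of $A\otimes A'\otimes A'^*\to A$ has a section, which lifts to $R$ by Lemma~\ref{lift}. Thus $A$ is a summand of $A\otimes A'\otimes A'^*$, and $A\in\CP^a$. By symmetry $\CP^g=\CP^a$; call this ideal $\CP$.

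By Lemma~\ref{lift}, $\CP/h$ embeds fully faithfully into both abelian categories, respecting products and braidings. By Lemma~\ref{enough}, every object of either category has a presentation by these projectives. So both categories are equivalent to the category of finitely presented contravariant functors on $\CP/h$. This gives $\Theta$.

Both products are biexact. Hence they, and their associativity and braiding constraints, are determined by their restrictions to $\CP/h$. An equivalence that respects products also respects units, so $\Theta$ is a braided tensor equivalence. For $Z\in\CT$, both reductions represent the functor $\Hom_\CT(-,Z)/h$ on $\CP/h$, so $\Theta$ matches them.

It remains to compare highest weights. The summands in \eqref{pieri} have distinct twists. By induction on $|\kappa|$, the equivalence of Corollary~\ref{words} therefore matches $\IC_{\nu(\kappa)}$ with $V_\kappa$ over $Q$. Call $Z\in\CT$ {\em polynomial} if $Z_Q$ is a sum of modules $V_\kappa$. Reduction does not change $\hw$, so the two reductions of a polynomial object have the same $\hw$.

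Write $\Theta(\IC_\nu)$ as a quotient of $\bar Z$ with $Z\in\CT$. Take $S=P_\sigma$, where the Steinberg weight $\sigma$ has very large entries and gaps. Over $Q$, the module $S\otimes Z$ is filtered by Kac modules $P_{\sigma+\mu}$, with $\mu$ a weight of $Z$. These are projective and of the form $V_\kappa$, so $S$ and $S\otimes Z$ are polynomial. The projective quotient $\bar S\otimes\Theta(\IC_\nu)$ of $\bar S\otimes\bar Z$ is a summand. Lifting its idempotent, we write it as $\bar Z'$ for a polynomial $Z'$. By Lemma~\ref{top}, both $\nu$ and $\hw(\Theta(\IC_\nu))$ equal $\hw(\bar Z')-\hw(\bar S)$.
\end{proof}

\begin{thm}\label{derived}
The realization functor $D^b(\CC(\BC))\to D(\BC)$ is an equivalence.
\end{thm}

\begin{proof}
For perverse $\CM$ and $i\ne0$, Lemma~\ref{dual} and Proposition~\ref{steinberg} give
\[\Hom\big(\Delta_\sigma\star(\CV^\vee)^{\star r},\CM[i]\big)=\Hom\big(\Delta_\sigma,\CM\star\CV^{\star r}[i]\big)=0.\]
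By Lemma~\ref{enough}, these objects are projective generators of $\CC(\BC)$. So higher Hom's in $D(\BC)$ between perverse sheaves can be computed by projective resolutions, and the functor is fully faithful. Its image contains the heart, which generates $D(\BC)$.
\end{proof}

These two theorems give Theorem~\ref{intro}. It remains to prove Propositions~\ref{lattice} and~\ref{steinberg}.

\section{Iwahori level}

\subsection{Typical monodromy}
Let $\Xi^!$ and $\Xi^*$ be the extensions from $G^\circ(\bO)$ to $K$ of the rank one local system of left type $\xi'$ and right type $\xi$, in perverse normalization. By Lemma~\ref{cells}, for dominant $\nu$ the sheaf
\begin{equation}\label{standard}
J^!_{\tau^\lambda}*\Xi^!*J^!_{\tau^\theta}
\end{equation}
is the $!$-extension of a rank one local system on $\BO^I_\nu$, up to shift. The same holds for $*$-extensions. The outer types of \eqref{standard} are trivial when $\Xi^!$ has type $\xi_\nu:=(q^{-\lambda},q^\theta)$.

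Call $(\xi',\xi)$ {\em typical} if $\xi'_j\ne\xi_i$ for all $i,j$. For Steinberg $\sigma$ the type $\xi_\sigma$ is typical.

\begin{lem}\label{xi}
Let $\Bbbk$ be a field, and let $(\xi',\xi)$ be typical.

\textup{(a)} We have $\Xi^!=\Xi^*=:\Xi$. Every complex of this type supported on $K$ is a sum of shifts of $\Xi$.

\textup{(b)} If $\CA$ is twisted equivariant on the left under a minimal parahoric subgroup $I\subsetneq\mathsf P\subset K$, then $\Xi*\CA=0$. The mirror statement holds for $G'$.

\textup{(c)} The functor $\Xi*-$ is $t$-exact on sheaves on $\Gr$.
\end{lem}

\begin{proof}
(a) View $g\in G/B$ as a flag $E$ in $\BC^N$, and let $E'$ be the flag in $\BC^{N-1}$ fixed by $B'$. Suppose that a rank one projector of $\BC^{N-1}$, extended by zero on $e_N$, preserves both flags. It generates a torus in the stabilizer of $g$, along which the left monodromy is some $\xi'_j$ and the right monodromy is some $\xi_i$. Then the orbit of $g$ carries no sheaves of our type. We show that such a projector exists for $g\notin G^\circ$.

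Choose a basis $(f_a)$ of $\BC^{N-1}$ adapted to both $E'$ and $E\cap\BC^{N-1}$, ordered by the latter flag. Then $E$ is obtained by inserting a vector $e_N+\sum x_af_a$ at some step $k$, and we may take $x_a=0$ for $a<k$. If some $x_a$ vanishes, project to $f_a$. If none vanishes and the two flags in $\BC^{N-1}$ are not opposite, a change $f_a\mapsto f_a+cf_b$ keeps the basis adapted and makes $x_b$ vanish. In the remaining case the flags are opposite, $k=1$, and all $x_a\ne0$. This is a single orbit. It must be $G^\circ$, where the stabilizers are trivial.

(b) The convolution factors through the $\mathsf P$-average of $\Xi$. By (a) the stalks of this average vanish off $G^\circ(\bO)$. They vanish everywhere, since the affine variety $G^\circ/B$ contains no projective line. The same applies to $B'\backslash G^\circ$.

(c) By cleanness, $\Xi*\CA$ is both the $!$ and the $*$ direct image of a perverse sheaf under the affine morphism $G^\circ(\bO)\times^I\Gr\cong(G^\circ/B)\times\Gr\to\Gr$.
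\end{proof}

\subsection{Proof of Proposition~\ref{lattice}}\label{proof lattice}
Let $R'$ be the localization of $R[z_1^{\pm1},\dots,z_{2N-1}^{\pm1}]$ at $(h)$. It is a discrete valuation ring with uniformizer $h$ and residue field $\BC(z)$. We work with $I'\times I$-equivariant sheaves over $R'$ whose outer types are the variables $z$.

For dominant $\nu$, let $\BM_\nu$ be the sheaf \eqref{standard} with these outer types, in perverse normalization. Modulo $h$, no simple reflection is integral for any of the types involved, and the type of $\Xi^!$ is typical. So all three factors are clean, and $\BM_\nu$ is clean. Hence $\RHom(\BM_\nu,\BM_{\nu'})$ is $R'$ for $\nu=\nu'$ and zero otherwise.

The point $g_\nu$ is fixed by loop rotation combined with $s^\lambda$ on the left and $s^\theta$ on the right. As in \eqref{twist}, and inverting the variables if necessary, we get
\[\vartheta|_{\BM_\nu}=v^{(\nu,\nu)}z^\nu.\]

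\begin{lem}\label{verma}
For regular $\nu$ we have $\BM_\nu\star\CV\cong\bigoplus_\mu\BM_{\nu+\mu}$, where $\mu$ runs over the weights of $V$.
\end{lem}

\begin{proof}
By Nakayama's lemma and the orthogonality above, it suffices to find the composition factors modulo $h$. For this we compute $\chi$. The function $\chi$ of nearby cycles depends only on the function $\chi$ of the original complex, and
\[\chi(\CV)=\pm(1_{\BP^{N-1}}-1_{\BP^{N-2}}).\]

Consider the family of flags of lattices obtained from the standard flag by an elementary modification at $x$, as in \cite{G1}. Let $\zeta$ be the specialization at $x=0$ of the constant function $1$ on this family. Fusion with $1_{\BP^{N-1}}$ is right convolution with $\zeta$. Indeed, the convolution family is a fiber bundle with this family as its fiber, and its map to the fusion family is proper and an isomorphism for $x\ne0$.

The value of $\zeta$ at a torus fixed point is the Euler characteristic of a Milnor fiber, which is the number of fixed points in that fiber. The $N$ fixed points of the general fiber tend to the points $\tau^{\eps_i}$. Therefore $\zeta=\sum_i1_{I\tau^{\eps_i}I}$. The function $1_{\BP^{N-2}}$ describes modifications of the lattice of rank $N-1$. In the same way, fusion with it is left convolution with $\sum_j1_{I'\tau^{\delta_j}I'}$.

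Under convolution with respect to the Euler characteristic, indicator functions of Iwahori cells multiply as in the extended affine Weyl group. So \eqref{standard} gives
\[\chi(\BM_\nu\star\CV)=\sum_\mu\pm\chi(\BM_{\nu+\mu}).\]
The product is perverse and the reductions of the $\BM_{\nu+\mu}$ are irreducible. Hence each of them occurs once, and nothing else occurs.
\end{proof}

Fix $r$ and a weight $\nu$ with all gaps larger than $r$. Put
\[E=\bigoplus_{\nu'}\Hom(\BM_{\nu'},\BM_\nu\star\CV^{\star r}),\]
and let $\omega\colon\End_{\CC(R)}(\CV^{\star r})\to\End_{R'}(E)$ be the action.

{\em The map $\omega$ is injective modulo $h$.} An endomorphism $f$ with $\bar f\ne0$ corresponds by duality to a nonzero morphism $\one\to\CV^{\star r}\star(\CV^\vee)^{\star r}$ over $\BC(z)$. This is a monomorphism, because $\one$ is irreducible. By exactness it stays a monomorphism after fusion with $\bar\BM_\nu\ne0$. So $\bar\BM_\nu\star\bar f\ne0$, and $\omega(f)$ is nonzero modulo $h$.

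{\em As an $\CH_r$-module, $E$ is isomorphic to $V^{\otimes r}\otimes_RR'$.} By Lemma~\ref{verma}, $E$ is a direct sum of lines $E_{\mathbf m}$ indexed by sequences $\mathbf m=(\mu_1,\dots,\mu_r)$ of weights of $V$. Let $\vartheta_a$ be the twist of $\BM_\nu\star\CV^{\star a}$, acting on $E$. The lines $E_{\mathbf m}$ are the joint eigenspaces of the $\vartheta_a$, with eigenvalues that remain distinct modulo $h$.

The operator $X_a=v^{-1}\vartheta_a\vartheta_{a-1}^{-1}$ is the monodromy of the $a$-th point around $0$ and the preceding points. Hence
\[X_{a+1}=T_aX_aT_a.\]
Also $T_a$ commutes with $\vartheta_b$ for $b\ne a$. There are two cases.

If $\mu_a=\mu_{a+1}$, then $T_a$ preserves $E_{\mathbf m}$. There $T_a^2=X_{a+1}X_a^{-1}$ equals $v^2$ if $\mu_a=\eps_i$, and $v^{-2}$ if $\mu_a=\delta_j$. By \eqref{quadratic}, $T_a$ acts by $v$ and $-v^{-1}$ respectively.

If $\mu_a\ne\mu_{a+1}$, then $T_a$ preserves $E_{\mathbf m}\oplus E_{s_a\mathbf m}$, and its component $E_{\mathbf m}\to E_{s_a\mathbf m}$ is invertible. Otherwise $E_{\mathbf m}/h$ would be an eigenline of $T_a$, forcing $X_{a+1}X_a^{-1}\equiv q^{\pm1}$ on it. But this eigenvalue is a power of $v$ times the ratio of two different variables $z$.

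It follows that the line of an ordered sequence with sum $\mu$ carries the character of \S\ref{powers}, and that it generates the sum of the lines of all rearrangements. This sum is thus a quotient of the signed permutation module $V^{\otimes r}_\mu\otimes R'$. The ranks are equal, so the two modules are isomorphic.

By the first assertion, $\Phi^g(f)$ is divisible by $h^n$ exactly when the action of $f$ on $E$ is. By the second, this happens exactly when $\Phi^a(f)$ is divisible by $h^n$. This proves Proposition~\ref{lattice}.\qed

\subsection{Cleanness}\label{cleanness}
From now on $\Bbbk=\BC$. Let $\CA^\theta_!$, $\CA^\theta_*$ and $\CA^\theta$ be the standard, costandard and irreducible perverse sheaves on $\Gr$ attached to the affine cell $I\tau^\theta K/K$. Their left type is $q^\theta$.

\begin{lem}\label{parity}
Let $\ell<\infty$, and let $\theta$ be strictly decreasing with all entries congruent modulo $\ell$. Then each composition factor of the kernel and of the cokernel of $\CA^\theta_!\to\CA^\theta_*$ is twisted equivariant under some minimal parahoric subgroup of $K$.
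\end{lem}

\begin{proof}
The type $\xi=q^\theta$ is scalar, so all finite reflections are integral for it. Take $\Xi$ of typical type $(\xi',\xi)$, with $\xi'$ the scalar $q^{\theta_1+1}$. The irreducibles of left type $\xi$ are the $\CA^{\theta'}$ with $\theta'\equiv\theta\pmod\ell$.

If $\theta'_i\le\theta'_{i+1}$ for some $i$, then $\CA^{\theta'}$ is equivariant under the $i$-th minimal parahoric subgroup, and $\Xi$ kills it. If $\theta'$ is strictly decreasing, Lemma~\ref{cells} shows that $\Xi*\CA^{\theta'}_!$ and $\Xi*\CA^{\theta'}_*$ are the $!$ and $*$ extensions from $\BO'_{\theta'}$. By exactness, $\Xi*\CA^{\theta'}$ is the intermediate extension.

It suffices to show that there is no $\Ext^1$ between these intermediate extensions. Indeed, $\Xi*\CA^\theta_!$ and $\Xi*\CA^\theta_*$ are then semisimple, hence irreducible, so $\Xi$ kills the kernel and the cokernel.

Write $j_w$ for $J^!_w$ shifted so as to be a sheaf in degree zero, and $C_s$ for the irreducible sheaf of a simple reflection, shifted in the same way. Let $\mathcal E$ be the class of iterated extensions of even shifts of the complexes $\Xi*j_w$, where $w$ is minimal in $Ww$. It is stable under right convolution with elements of length zero. We claim that it is stable under right convolution with $C_s$.

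For minimal $w$, either $ws$ is minimal too, or $ws=s'w$ for a simple $s'\in W$. In the second case $s$ is integral, since $s'$ is. Then $j_w*C_s$ is equivariant under the parahoric subgroup of $s'$, and $\Xi$ kills it. In the first case, if $s$ is integral, $j_w*C_s$ is an extension of $j_w$ and $j_{ws}$, shifted by $0$ or $-2$. If $s$ is not integral, it is $j_{ws}$ shifted by $0$ or $-2$. This proves the claim.

For $w$ minimal in $Ww$ we have $wK=\tau^{\theta''}K$ with $\theta''$ weakly decreasing. The map from the cell of $w$ to its image in $\Gr$ has affine spaces as fibers. If $\theta''$ has two equal entries, the image is stable under a minimal parahoric subgroup, and $\Xi$ kills the direct image of $j_w$. So direct images on $\Gr$ of objects of $\mathcal E$ have stalks of a single parity, and only on the orbits $\BO'_{\theta''}$.

All our monodromies have finite order. By the decomposition theorem, $\CA^{\theta'}$ is a shift of a summand of the direct image of a product of sheaves $C_s$ and an element of length zero. Hence $\Xi*\CA^{\theta'}$ has stalks only in degrees congruent to
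\[\dim\BO'_{\theta'}\equiv(N-1)\textstyle\sum\theta'_i\pmod2.\]
The same holds for costalks, by Verdier duality and the result for $q^{-1}$. This parity is constant on each component of $\Gr$, and the stabilizers are pro-unipotent. So all odd $\Ext$ groups between these sheaves vanish.
\end{proof}

Let $\sigma=(\lambda,\theta)$ be Steinberg, and take $\Xi$ of type $\xi_\sigma$. Let $\CB_!,\CB_*$ be the $!$ and $*$ extensions from $K'\tau^\lambda I'$. By Lemma~\ref{cells}(b), up to a common shift,
\begin{equation}\label{triple}
\Delta_\sigma=\CB_!*\Xi*\CA^\theta_!,\qquad\nabla_\sigma=\CB_**\Xi*\CA^\theta_*.
\end{equation}

If $\ell=\infty$, no other cell carries sheaves of the same type, so $\CA^\theta_!=\CA^\theta_*$ and $\CB_!=\CB_*$. If $\ell<\infty$, Lemmas~\ref{parity} and~\ref{xi}(b) give $\Xi*\CA^\theta_!=\Xi*\CA^\theta_*$. Inversion, followed by conjugation by the longest element of the Weyl group, turns $\CB_!,\CB_*$ into the sheaves of Lemma~\ref{parity} for $G'$ and $q^{-1}$. So $\CB_!*\Xi=\CB_**\Xi$ as well; for $N=2$ this is trivial, since the cell is a point. In all cases we conclude that $\Delta_\sigma=\nabla_\sigma$.

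\subsection{Proof of Proposition~\ref{steinberg}}\label{proof steinberg}
We claim that
\begin{equation}\label{linkage}
\RHom(\Delta_\sigma,\Delta_\nu)=0\qquad\text{for every relevant }\nu\ne\sigma.
\end{equation}

Write $\nu=(\lambda',\theta')$, and let $\Delta^I_\nu$ be the sheaf \eqref{standard} for $\nu$ with trivial outer types. Let $\pi$ be the proper smooth projection from $I'\backslash G(\bF)/I$ to $K'\backslash G(\bF)/K$. Since $\nu$ is relevant, $\Delta^I_\nu$ is, up to shift, the extension by zero of the restriction of $\pi^*\Delta_\nu$ to $\BO^I_\nu$. So $\pi_*\Delta^I_\nu$ is a nonzero iterated extension of shifts of $\Delta_\nu$, governed by the compactly supported cohomology of a fiber.

{\em Suppose that $\xi_\nu$ is a permutation of $\xi_\sigma$.} For $\ell=\infty$ this forces $\nu=\sigma$, so $\ell<\infty$ and $\xi_\nu=\xi_\sigma$. If $\theta'$ or $\lambda'$ had two equal entries, Lemma~\ref{xi}(b) would give $\pi_*\Delta^I_\nu=0$. Hence $\nu$ is regular, and so it is Steinberg. Then $\Delta_\nu=\nabla_\nu$, and \eqref{linkage} follows.

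{\em Suppose that $\xi_\nu$ is not a permutation of $\xi_\sigma$.} The complex $\RHom(\Delta_\sigma,\Delta_\nu)$ is a costalk, so it is bounded. If it were nonzero, its top cohomology would survive in $\RHom(\Delta_\sigma,\pi_*\Delta^I_\nu)$. It therefore suffices to prove the vanishing of
\[\RHom(\pi^*\Delta_\sigma,\Delta^I_\nu)=\RHom(\CZ,\Xi^!),\qquad\CZ=J^*_{\tau^{-\lambda'}}*\pi^*\Delta_\sigma*J^*_{\tau^{-\theta'}}.\]
Here $\Xi^!$ and $\CZ$ have type $\xi_\nu$, and $\Xi^!$ is supported on the closed subset $K$. We show that $\CZ$ has no stalks on $K$.

By \eqref{triple}, $\CZ$ is an iterated extension of shifts of complexes $J^!_{w'}*\Xi*J^!_w$, with $\Xi$ of type $\xi_\sigma$. Let $\tau^{\theta''}$ be the dominant translation in $WwW$. Then $J^!_w=\CF_1*J^!_{\tau^{\theta''}}*\CF_2$, where $\CF_1,\CF_2$ are products of sheaves $J^!_s$ and $J^*_s$ with $s\in W$. Treating $w'$ in the same way, we get
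\[J^!_{w'}*\Xi*J^!_w=\CF'_1*J^!_{\tau^{\lambda''}}*(\CF'_2*\Xi*\CF_1)*J^!_{\tau^{\theta''}}*\CF_2.\]
The bracket is supported on $K$, and its type is a permutation of $\xi_\sigma$. By Lemma~\ref{xi}(a) it is a sum of shifts of the sheaf $\Xi$ of that type. By \eqref{standard}, the whole complex has stalks only on $K'g_{\nu''}K$, where $\nu''=(\lambda'',\theta'')$. This set meets $K$ only if $\nu''=0$. In that case the type of the complex would be a permutation of $\xi_\sigma$, contrary to assumption. This proves \eqref{linkage}.

Now let $\CM$ be perverse. Filter it by the extensions by zero of its restrictions to orbits. By \eqref{linkage}, $\RHom(\Delta_\sigma,\CM)$ is the stalk of $\CM$ at $\BO_\sigma$ in perverse normalization, so it lies in degrees $\le0$. It also lies in degrees $\ge0$, because both sheaves are perverse. Finally, $\RHom(\CM,\nabla_\sigma)$ is the dual of the same stalk. This proves Proposition~\ref{steinberg}, and with it Theorem~\ref{intro}.\qed

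\end{document}
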